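\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks=true]{hyperref}

\title{Explicit Bounds for Mordell--Weil Ranks with Transcendental Bad Places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety of dimension $g$ over $K=\mathbb C(t)$ with trivial $K/\mathbb C$-trace. By the Lang--N\'eron theorem, $A(K)$ has finite rank $\rho$. When $A$ is the Jacobian of a non-isotrivial curve $C$ of genus $g>1$, Yu \cite{Yu} proved that
$$\sharp C(K)\le(16g^2+32g+184)(20g)^\rho.$$
A bound independent of $\rho$ follows from the geometric Lang conjecture \cite{CHM,AV}, of which OpenAI has announced a proof (cf. \cite{GHX,Stable}). The rank itself is much less understood. Even for $g=1$, it is unknown whether $\rho$ is bounded. The largest known value is $76$ \cite{Rank}, and in positive characteristic the ranks are unbounded \cite{Ulmer}. The classical upper bound is linear in the number of bad places (cf. \cite{Raynaud}).

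\begin{thm}[Grothendieck--Ogg--Shafarevich]
\label{GOS}
Let $S\subseteq\mathbb C$ be the set of finite places of bad reduction of $A$, and $s=\sharp S$. Then $\rho\le2gs$.
\end{thm}

We show that this bound improves greatly when $S$ contains transcendental numbers. Denote by $h$ the \emph{height} of $A$, that is, the degree of the bundle of invariant differentials of its N\'eron model over $\mathbb P^1$. It is positive if $A$ is non-constant.

\begin{thm}
\label{Main}
Let $A/K$ be a non-constant simple abelian variety of dimension $g$, and let $\lambda\ge\max\{g+1,2g^2s/h\}$ be an integer.
\begin{itemize}
\item[(1)] If $\tau$ is the transcendence degree of $\mathbb Q(S)$ over $\mathbb Q$, then
$$\rho\,(\tau-2\lambda)\le50g^2\lambda^2s.$$
\item[(2)] If, for some algebraically closed field $k_0\subseteq\mathbb C$, we have
$$1\le\sharp(S\setminus k_0)\le\frac{h}{4g^2},$$
then $\rho\le8g^2(g+1)\lambda$.
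\end{itemize}
\end{thm}

Here simple means simple over $K$. For elliptic curves and Jacobians, Noether's formula gives $s\le12h$, so we can take $\lambda=24g^2$. Their ranks are therefore bounded in terms of $g$ and $\varepsilon$ whenever $\tau\ge\varepsilon s$. There is no hypothesis on the reduction types or on the heights of generators.

Consider a family of elliptic surfaces of height $h\ge1$ with $d$ moduli, whose very general member has rank $\rho>0$. The set $S$, together with the $j$-invariant if that is constant, determines an elliptic curve up to finitely many choices. Hence $\tau\ge d-1$ for a very general member, and
$$d\le49+345600\,\frac h\rho.$$
So the loci of rank $\rho$ have dimension $O(h/\rho)$ in a moduli space of dimension $10h-2$. We have not optimized the constants.

Part (1) has the form $\rho=O(s/\tau)$. To see how sharp this is, pull back an elliptic curve with $s\ge3$ by a very general rational function of large degree. The rank does not decrease, and the new ratio $s/\tau$ is at most $(s+1)/2$. A bound $\rho=o(s/\tau)$ would thus improve Theorem \ref{GOS} to $\rho=o(s)$ for all elliptic curves, which is not known.

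These results fall short of the boundedness of ranks. They say nothing when $S\subseteq\bar{\mathbb Q}$, and part (1) adds nothing to Theorem \ref{GOS} when $\tau$ is small. However, part (1) comes from the following structure theorem, which applies for every $\tau$. It says that large rank forces all bad places to satisfy a single differential equation of small degree.

\begin{thm}
\label{main}
Let $A$ and $\lambda$ be as in Theorem \ref{Main}, and assume $\rho\ge20g\lambda^2$. For every derivation $\partial$ of the field $\mathbb C$, there is a non-zero polynomial $Q\in\mathbb C[x,y]$ with
$$\deg_xQ\le20g^2\lambda\,\frac s\rho,\qquad\deg_yQ\le2\lambda,$$
such that $Q(a,\partial a)=0$ for all $a\in S$.
\end{thm}

The closest earlier results use first-order deformations. Cox \cite{Cox} studied the codimension of the locus of elliptic surfaces with an extra section. Kloosterman \cite{Kloosterman} treated the loci of large Picard number, whose largest components come from reducible fibers. Pirola \cite{Pirola} proved that hyperelliptic curves in an abelian variety are rigid up to translation, which is a statement on quadratic twists of a constant abelian variety. In another direction, the rank of a fixed non-isotrivial elliptic curve is bounded in Kummer towers \cite{Kummer}.

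Our proof uses derivatives of high order. The derivation $\partial$ places $A$ in a family with a parameter $u$, so the logarithms of rational points become functions of two variables $t$ and $u$. As observed by Manin \cite{Manin}, an operator annihilating the periods sends these logarithms to single-valued functions. If its coefficients have small degree in $t$, these functions vanish. A Wronskian estimate, of the kind used for zero lemmas in transcendence theory, produces so many such operators that the space of $n$-jets of the logarithms grows only linearly in $n$. If $\rho$ is large, they then solve a non-holonomic system of differential equations. Its characteristic variety is a hypersurface, by the purity theorem of Gabber and Kashiwara, and the equation of this hypersurface gives $Q$. None of the announced results mentioned above is used.

From now on, $A$ and $\lambda$ are as in Theorem \ref{Main}, and $\partial$ is a derivation of $\mathbb C$. Put $e=\lceil h/g\rceil$, so that
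$$2gs\le\lambda e.$$
By the Riemann--Roch theorem, the N\'eron model has a non-zero global invariant differential $\omega$ vanishing to order at least $e$ at $t=\infty$. We fix one.

\section{Periods and logarithms}

This section constructs the family attached to $\partial$ and a space of multivalued functions on it. We then describe their growth and monodromy.

The division algebra $D=\mathrm{End}_K(A)\otimes\mathbb Q$ has dimension at most $2g$. Choose points $P_1,\dots,P_r\in A(K)$ forming a $D$-basis of $A(K)\otimes\mathbb Q$. Then $r\ge\rho/(2g)$. After taking multiples, we may assume that they are sections of the identity component $\mathcal A$ of the N\'eron model.

The constants of $\partial$ form an algebraically closed field $\mathbb C^\partial$. Choose a smooth finitely generated $\mathbb C^\partial$-subalgebra $\Lambda\subseteq\mathbb C$ over which $\mathcal A$, $\omega$ and the $P_i$ are defined. We require that $\Lambda$ contain $S$ and the inverses of the non-zero differences of elements of $S$, and that $\mathcal A$ be an abelian scheme away from $S\cup\{\infty\}$. At each bad place, $A$ becomes semi-abelian after extracting a root of the local parameter. We spread out these semi-abelian models as well.

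The inclusion $\Lambda\subseteq\mathbb C$ is a complex point of $\mathrm{Spec}(\Lambda)$, and $\partial$ is a tangent vector there. Choose a smooth connected affine complex curve $U$ with an \'etale coordinate $u$, and a morphism $U\to\mathrm{Spec}(\Lambda)$ sending the vector $\partial_u$ at some $u_0\in U$ to this tangent vector. Pull everything back to $U$. Each $a\in S$ becomes a regular function $a(u)$, with
$$a(u_0)=a,\qquad a'(u_0)=\partial a.$$
This function is constant if $\partial a=0$. The graphs $\Gamma_a=\{t=a(u)\}$ are disjoint. Put
$$X=U\times\mathbb A^1,\qquad Y=X\setminus\bigcup_{a\in S}\Gamma_a.$$
We obtain an abelian scheme over $Y$ whose restriction to $u=u_0$ is the original one.

Fix a base point of $Y$ above $u_0$. Let $\Pi$ be the complex vector space spanned by the germs of the periods of $\omega$. Let $Z$ be the space spanned by $\Pi$ and the germs of the logarithms
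$$z_i=\int_0^{P_i}\omega,\qquad i=1,\dots,r.$$
The group $\pi_1(Y)$ acts on $\Pi$ and $Z$ by analytic continuation, and it acts trivially on $Z/\Pi$.

\begin{lem}
\label{growth}
There is $\epsilon>0$ such that every branch of every $z\in Z$ satisfies
$$z=O(|t-a(u)|^{-1+\epsilon})\ \text{ near }\Gamma_a,\qquad z=O(|t|^{1-e-\epsilon})\ \text{ near }t=\infty,$$
on sectors and locally uniformly in $u$. Near each point of $X$, each $z_i$ agrees with a holomorphic function up to a period. Near $t=\infty$, it agrees up to a period with a holomorphic function which is $O(|t|^{-e})$.
\end{lem}

\begin{proof}
Let $w$ be $t-a(u)$ or $1/t$, and let $w=w_1^N$ be the chosen cover with semi-abelian reduction. A N\'eron differential has a pole of order at most $N-1$ in $w_1$ on the semi-abelian model (cf. \cite{Edixhoven}). The periods of a regular invariant differential on a semi-abelian scheme are $O(|\log w_1|)$. This gives the estimates for $\Pi$.

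The exponential map of $\mathcal A$ is a surjective local isomorphism. So each $P_i$ has a holomorphic logarithm near any point of $U\times\mathbb P^1$. Pairing it with $\omega$ gives the remaining assertions.
\end{proof}

The first part of the next lemma is a linear form of Andr\'e's independence theorem for abelian logarithms \cite{Andre}. We include a proof.

\begin{lem}
\label{monodromy}
\begin{itemize}
\item[(1)] We have $\dim Z\ge\rho/(2g)$.
\item[(2)] Let $Z'\subseteq Z$ be a non-zero subspace stable under $\pi_1(Y)$. For every $a\in S$, a loop around $\Gamma_a$ acts non-trivially on $Z'$.
\end{itemize}
\end{lem}

\begin{proof}
Let $G=\pi_1(\mathbb C\setminus S)$, the fundamental group of the fiber of $Y$ above $u_0$. Let $V$ be its representation on the first rational homology of $A$. By \cite[\S4]{Deligne}, $V$ is semisimple, and $\mathcal R=\mathrm{End}_G(V)$ is a Hodge structure of weight $0$ whose Hodge classes form $D$ and include the center. The center is therefore a field. So the irreducible constituents of $V_{\mathbb C}$ are conjugate under $\mathrm{Aut}(\mathbb C)$. Integration of $\omega$ gives a non-zero $G$-equivariant surjection $\pi:V_{\mathbb C}\to\Pi$.

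(1) The class map $A(K)\otimes\mathbb Q\to H^1(G,V)$ is injective since the trace is trivial \cite{Manin}. Its image consists of Hodge classes in the parabolic cohomology, which is pure of weight $0$ \cite{Zucker}. Hence the kernel $\mathcal K$ of
$$\mathcal R^r\longrightarrow H^1(G,V),\qquad(f_i)\longmapsto\sum f_i[P_i]$$
is a Hodge substructure and a left $\mathcal R$-submodule. So is its orthogonal complement for the polarization $\sum\mathrm{tr}(f_if_i'^*)$, where $*$ is the adjoint for a polarization of $A$. The projections to $\mathcal K$ of the standard basis vectors are thus Hodge classes generating $\mathcal K$. They are $D$-linear relations among the $P_i$, so $\mathcal K=0$.

Choose a $G$-equivariant section $\iota$ of $\pi$. If $\sum c_iz_i\in\Pi$ with $c_i\in\mathbb C$, then $\sum c_i\iota\pi[P_i]=0$ in $H^1(G,V_{\mathbb C})$. Since $\iota\pi$ is a non-zero element of $\mathcal R_{\mathbb C}$, all $c_i$ vanish. Therefore $\dim Z\ge r$.

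(2) Suppose $Z'\cap\Pi=0$. Then the elements of $Z'$ are single-valued. By Lemma \ref{growth}, they extend holomorphically to $X$ and tend to $0$ as $t\to\infty$. So they vanish, a contradiction.

Thus $Z'$ contains a copy of an irreducible constituent of $V_{\mathbb C}$. If a loop around $a$ acted trivially on it, this loop would act trivially on all its conjugates, and hence on $V$. Then $A$ would have good reduction at $a$.
\end{proof}

\section{Differential equations}

Put $k=\mathbb C(U)$ and $M=k(t)$. Let $\mathcal D=M[\partial_t,\partial_u]$ be the ring of differential operators, and $\mathcal D_n$ the space of operators of order at most $n$. They act on meromorphic germs at the base point. Let $I\subseteq\mathcal D$ be the left ideal annihilating $Z$, and $I_n=I\cap\mathcal D_n$. We first show that $I$ is large.

\begin{prop}
\label{count}
Let $\mathcal B$ be the $k$-span of finitely many monomials $t^i\partial_t^p\partial_u^q$ with $0\le i<e$. For $a\in S$, let $n_a$ be the maximum over these monomials of $p+q$ if $a(u)$ is non-constant, and of $p$ otherwise. Then
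$$\dim_k\mathcal B/(\mathcal B\cap I)\le2g\sum_{a\in S}(n_a+g+1).$$
\end{prop}

\begin{proof}
Suppose that $L\in\mathcal B$ annihilates $\Pi$. After clearing denominators in $k$, Lemma \ref{growth} shows that $Lz_i$ is single-valued, holomorphic on $X$, and $O(1/|t|)$ at infinity. Hence $Lz_i=0$ and $L\in I$. In other words, $\mathcal B\cap I$ is the kernel of $L\mapsto L\omega$, where $L$ acts on relative de Rham cohomology by the Gauss--Manin connection.

Put $\nu=\sum(n_a+g+1)$ and assume that the proposition fails. Then more than $2g\nu$ of the monomials send $\omega$ to $k$-linearly independent algebraic sections of the de Rham bundle. On a general fiber $u=u_1$ of $Y$, these sections are $\mathbb C$-linearly independent. The bundle has rank $2g$. So some non-zero combination $\theta$ of them vanishes to order at least $\nu$ at a chosen point $t_0$ of this fiber.

Let $y_1,\dots,y_d$ be a basis of the space of periods of $\theta$, viewed as functions of $t$. Here $1\le d\le2g$. Their Wronskian $W$ is non-zero and vanishes to order at least $d\nu$ at $t_0$. By Lemma \ref{growth} and Cauchy's estimates, $W$ tends to $0$ at infinity, and near $a(u_1)$ we have
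$$W=O\left(|t-a(u_1)|^{-d(n_a+1)-d(d-1)/2}\right).$$
The local monodromies are quasi-unipotent, so some power $W^N$ is a rational function. The degree of its divisor is at least
$$Nd\left(\nu-\sum_{a\in S}\left(n_a+1+\frac{d-1}2\right)\right)>0,$$
which is impossible.
\end{proof}

Let $\mathcal B_n$ be the $k$-span of all $t^i\partial_t^p\partial_u^q$ with $0\le i<e$ and $p+q\le n$. Proposition \ref{count} gives
\begin{equation}
\label{codim}
\dim_k\mathcal B_n/(\mathcal B_n\cap I)\le2gs(n+\lambda)\le\lambda e(n+\lambda).
\end{equation}
Put $R_n=\dim_M\mathcal D_n/I_n$. Multiplying a basis of $\mathcal D_n/I_n$ of the form $\partial_t^p\partial_u^q$ by $1,t,\dots,t^{e-1}$ gives $eR_n$ elements which are independent over $k$. Hence
\begin{equation}
\label{linear}
R_n\le\lambda(n+\lambda).
\end{equation}

Write $\xi,\eta$ for the symbols of $\partial_t,\partial_u$, and $F_j$ for the space of forms of degree $j$ in $M[\xi,\eta]$. We need the two-variable case of the theorems of Macaulay and Gotzmann.

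\begin{lem}
\label{binary}
For a non-zero subspace $W\subseteq F_j$, we have $\dim F_1W\ge\dim W+1$. If equality holds, then $W=\sigma_0F_{\dim W-1}$ for some form $\sigma_0$.
\end{lem}

\begin{proof}
We use induction on $j$. Put $W'=\{f\in F_{j-1}:F_1f\subseteq W\}$. Then $\xi W\cap\eta W=\xi\eta W'$, so $\dim F_1W=2\dim W-\dim W'$. This settles the case $W'=0$. Otherwise
$$\dim W\ge\dim F_1W'\ge\dim W'+1,$$
which gives the inequality. Equality forces $W=F_1W'$ with $W'$ of the stated form.
\end{proof}

We also use two standard facts. First, a $\mathcal D$-module of finite dimension $d$ over $M$ has at most $d$ linearly independent homomorphisms to the field of meromorphic germs. The second is the \emph{purity theorem} of Gabber and Kashiwara (cf. \cite[Appendix IV]{Bjork}). Consider a finitely generated module over the ring of differential operators of a smooth affine complex variety. If all its non-zero submodules have characteristic varieties of dimension $d$, then every irreducible component of its characteristic variety has dimension $d$.

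\begin{prop}
\label{symbol}
Assume $\rho\ge20g\lambda^2$. There are an integer $n\ge\rho/(4g\lambda)$ and a non-zero polynomial $\sigma\in k[t,\xi,\eta]$, homogeneous of degree at most $2\lambda$ in $(\xi,\eta)$, such that
\begin{itemize}
\item[(1)] $\sigma$ divides in $k[t,\xi,\eta]$ the principal symbol of every element of $\mathcal B_n\cap I$;
\item[(2)] $\sigma(a(u),1,-a'(u))=0$ for every $a\in S$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: choice of $n$.} Let $W_j\subseteq F_j$ be the space of symbols of degree $j$ of $I_j$, and put
$$H_j=R_j-R_{j-1}=j+1-\dim W_j.$$
Since $F_1W_j\subseteq W_{j+1}$, Lemma \ref{binary} shows that $H_j\le j$ implies $H_{j+1}\le H_j$.

Take $n_0=\lceil\rho/(4g\lambda)\rceil\ge5\lambda$. By \eqref{linear} and Lemma \ref{monodromy},
\begin{equation}
\label{room}
R_{n_0+2\lambda}\le\frac\rho{4g}+\lambda+3\lambda^2<\frac\rho{2g}\le\dim Z.
\end{equation}
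If $H_j=0$, then $\dim Z\le\dim_M\mathcal D/I=R_j$. So $H_j\ge1$ for $j\le n_0+2\lambda$.

If $H_{n_0}>2\lambda$, then $H_j>2\lambda$ for $2\lambda\le j\le n_0$. This gives
$$R_{n_0}>2\lambda(n_0-2\lambda)\ge\lambda(n_0+\lambda),$$
contrary to \eqref{linear}. Therefore
$$2\lambda\ge H_{n_0}\ge\dots\ge H_{n_0+2\lambda}\ge1.$$
Choose $n$ with $n_0\le n<n_0+2\lambda$ and $H_n=H_{n+1}$, and call this value $m$. By Lemma \ref{binary}, $W_n=\sigma_0F_{n-m}$ for a form $\sigma_0$ of degree $m\le2\lambda$.

\emph{Step 2: the ideal generated by $I_n$.} For $j\ge n$, put $I'_j=\mathcal D_{j-n}I_n$. Its symbols of degree $j$ form the space $\sigma_0F_{j-m}$. We claim that
$$I'_{j+1}\cap\mathcal D_j=I'_j.$$
This is clear for $j=n$, and we proceed by induction. Write an element of the left side as
$$L=\partial_tL_1+\partial_uL_2+L_3,\qquad L_1,L_2,L_3\in I'_j.$$
Its symbol of degree $j+1$ vanishes. So the symbols of degree $j$ of $L_1$ and $L_2$ are $\eta f$ and $-\xi f$ for some $f\in\sigma_0F_{j-1-m}$. Choose $L_0\in I'_{j-1}$ with symbol $f$. By induction, $L_1-\partial_uL_0$ and $L_2+\partial_tL_0$ lie in $I'_{j-1}$. The claim follows from
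$$L=\partial_t(L_1-\partial_uL_0)+\partial_u(L_2+\partial_tL_0)+L_3.$$

Let $\mathcal N=\mathcal D/\mathcal DI_n$, filtered by order. By the claim, its graded piece of degree $j\ge n$ is $F_j/\sigma_0F_{j-m}$. Choose $c\in\mathbb C$ with $\xi+c\eta$ prime to $\sigma_0$. Then $\partial_t+c\partial_u$ raises the order of every element of order at least $n$. So every finite-dimensional submodule of $\mathcal N$ lies in the image of $\mathcal D_{n-1}$. The sum $\mathcal T$ of all such submodules thus satisfies
$$\dim_M\mathcal T\le R_{n-1}<\dim Z$$
by \eqref{room}.

Each $z\in Z$ defines a homomorphism $L\mapsto Lz$ on $\mathcal N$. By the last inequality, some non-zero $z$ gives a homomorphism vanishing on $\mathcal T$. Let $J\subseteq\mathcal D$ be the inverse image of $\mathcal T$. Then
$$Z'=\{z\in Z:Jz=0\}$$
is non-zero and stable under $\pi_1(Y)$. Moreover, $\mathcal D/J$ is non-zero and has no non-zero finite-dimensional submodule.

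\emph{Step 3: the characteristic variety.} Let $\mathcal D_X\subseteq\mathcal D$ be the ring of operators regular on $X$, and $J_X=J\cap\mathcal D_X$. The module $\mathcal D_X/J_X$ embeds in $\mathcal D/J$. Each of its non-zero submodules therefore has infinite generic rank, and is not holonomic. Since $J_X\ne0$, the characteristic variety of each such submodule has dimension exactly $3$.

By the purity theorem, the common zero set in $T^*X$ of the principal symbols of $J_X$ is a hypersurface. Over the generic point of $U$, it has a squarefree equation $\sigma\in k[t,\xi,\eta]$, homogeneous in $(\xi,\eta)$. As $I_n\subseteq J$, we get (1). For the same reason $\sigma$ divides every element of $W_n$ in $M[\xi,\eta]$. So it divides $\sigma_0$, and its degree in $(\xi,\eta)$ is at most $2\lambda$.

Suppose that (2) fails for $a$, and put $w=t-a(u)$. At a general point of $\Gamma_a$, some $L\in J_X$ has a principal symbol which does not vanish on $dw$. Near this point, the curves $w=\epsilon$ are non-characteristic for $L$. A branch of any $z\in Z'$ has holomorphic Cauchy data on a disc of fixed radius in such a curve, for every small $\epsilon\ne0$. The domain of existence in the linear Cauchy--Kovalevskaya theorem depends only on $L$ and this radius (cf. \cite[\S9.4]{Hormander}). Taking $\epsilon$ small, we see that the branch extends holomorphically across $\Gamma_a$. So a loop around $\Gamma_a$ acts trivially on $Z'$, contrary to Lemma \ref{monodromy}(2).
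\end{proof}

\section{Proof of the main theorem}

We first deduce Theorem \ref{Main}(1) from Theorem \ref{main}, and then prove the latter. Theorem \ref{Main}(2) comes from a second application of Proposition \ref{count}.

\begin{proof}[Proof of Theorem \ref{Main}(1)]
Since $\tau\le s$, we may assume $\rho\ge20g\lambda^2$. Put $\delta=\lfloor20g^2\lambda s/\rho\rfloor$, and choose algebraically independent elements $a_1,\dots,a_\tau\in S$. There is a derivation $\partial$ of $\mathbb C$ with $\partial a_i=a_i^{\delta+1}$ for all $i$. Let $Q$ be given by Theorem \ref{main}. As $\deg_xQ\le\delta$, the polynomial $Q(x,x^{\delta+1})$ is non-zero. It has degree at most $\delta+2\lambda(\delta+1)$ and vanishes at each $a_i$. Since $\lambda\ge2$, we get
$$\tau-2\lambda\le(2\lambda+1)\delta\le50g^2\lambda^2\frac s\rho.$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $n$ and $\sigma$ from Proposition \ref{symbol}, and put $\delta=\deg_t\sigma$. The principal symbols of $\mathcal B_n\cap I$ are multiples of $\sigma$ of degree less than $e$ in $t$. Counting them order by order gives
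$$\dim_k(\mathcal B_n\cap I)\le\max\{e-\delta,0\}\binom{n+2}2.$$
On the other hand, $\dim_k\mathcal B_n=e\binom{n+2}2$. By \eqref{codim} and $n\ge5\lambda$,
$$\min\{\delta,e\}\le\frac{4gs(n+\lambda)}{n^2}\le\frac{5gs}n\le\frac{5\lambda e}{2n}<e.$$
Hence
$$\delta\le\frac{5gs}n\le20g^2\lambda\frac s\rho.$$
Multiply $\sigma$ by an element of $k^\times$ so that its coefficients are regular at $u_0$ and do not all vanish there. Then
$$Q(x,y)=\sigma(x,1,-y)|_{u=u_0}$$
is non-zero and has the required degrees. By Proposition \ref{symbol}(2), it vanishes at $(a,\partial a)$ for every $a\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}(2)]
Choose $b\in S\setminus k_0$, and a derivation $\partial$ which vanishes on $k_0$ but not on $b$. Then $b(u)$ is non-constant, and at most $e/(4g)$ of the functions $a(u)$ are non-constant.

Put $n=2(g+1)\lambda$. Let $\mathcal B$ be the $k$-span of the operators $t^i\partial_u^q$ with $0\le i<e$ and $0\le q\le n$. By Proposition \ref{count},
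$$\dim_k\mathcal B/(\mathcal B\cap I)\le\frac{en}2+2gs(g+1)\le en<\dim_k\mathcal B.$$
So $Z$ is annihilated by a non-zero operator of order at most $n$ involving only $\partial_u$.

Move the base point to a general point $(u_1,t_1)$ of $Y$. For $c$ near $t_1$, the restrictions of the elements of $Z$ to $t=c$ solve an ordinary differential equation of order at most $n$. Hence
$$Z_c=\{z\in Z:z|_{t=c}=0\}$$
has codimension at most $n$. The intersection of all $Z_c$ is zero, and $\dim\Pi\le2g$. So there is an intersection $Z''$ of at most $2g$ of them with $Z''\cap\Pi=0$.

Over a Zariski open subset of $\mathbb A^1$, the map $t:Y\to\mathbb A^1$ is a topological fibration with connected fibers. The image $N$ of the fundamental group of a general fiber is therefore normal in $\pi_1(Y)$. It preserves each $Z_c$. For $\gamma\in N$ and $z\in Z''$, we have
$$\gamma z-z\in Z''\cap\Pi=0.$$
Thus $Z''$ lies in the space $Z^N$ of invariants, which is stable under $\pi_1(Y)$. Since $b(u)$ is non-constant, $N$ contains a loop around $\Gamma_b$. Lemma \ref{monodromy}(2) gives $Z^N=0$. So $Z''=0$ and $\dim Z\le2gn$. By Lemma \ref{monodromy}(1),
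$$\rho\le4g^2n=8g^2(g+1)\lambda.$$
\end{proof}

\end{document}
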